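\documentclass[11pt]{article}
\usepackage{amsmath,latexsym,amssymb}
\numberwithin{equation}{section}

\title{The Curvature Dichotomy in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\CC}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\calC}{\mathcal C}
\newcommand{\calF}{\mathcal F}
\newcommand{\calH}{\mathcal H}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calV}{\mathcal V}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

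\begin{document}

\maketitle

\begin{abstract}
Mazzeo and Taylor showed that the Poincar\'e metrics of an exhaustion of an
open Riemann surface either tend to zero or converge to a complete metric of
curvature $-1$. We extend this dichotomy to all Stein manifolds, and more
generally to all increasing unions of complete K\"ahler--Einstein domains of
negative curvature. Either the volume forms tend to zero, or the metrics
converge smoothly to a complete K\"ahler--Einstein metric on the complement of
a proper analytic subset. It follows that a Stein manifold has a complete
K\"ahler--Einstein metric of negative curvature if and only if it has a
Hermitian metric, complete or not, with Ricci curvature at most $-1$.
\end{abstract}

\section{Introduction}

Let $M$ be a connected complex manifold of dimension $n$. By a
{\it Cheng--Yau metric} on $M$ we mean a complete K\"ahler metric $\om$ with
$\Ric(\om)=-\om$. If a volume form is written locally as
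$V=e^u\,i^{n^2}dz\wedge d\bar z$, with $dz=dz_1\wedge\dots\wedge dz_n$, we put
$\ddb\log V=\ddb u$. The Ricci form of a Hermitian metric $h$ is
$\Ric(h)=-\ddb\log h^n$. Thus the Einstein condition is an equation for
$V=\om^n$:
\begin{equation}
(\ddb\log V)^n=V,\qquad \ddb\log V>0.
\label{1.1}
\end{equation}
For $n=1$ this is the equation $\Delta u-e^{2u}=K_0$ for a conformal metric
$e^{2u}g_0$ of curvature $-1$, and a Cheng--Yau metric is a Poincar\'e metric.

Mazzeo and Taylor \cite{MT} study this equation on an arbitrary open Riemann
surface by exhausting it with smoothly bounded domains. The Poincar\'e metrics
of these domains decrease, and their limit is either zero or a Poincar\'e
metric. The latter happens exactly when the surface has some conformal metric
of curvature $\le-1$ (Proposition 7.1 and Corollary 7.3 of \cite{MT}).
Completeness of the limit is obtained there by way of the uniformization
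theorem.

The same procedure can be set up in any dimension. In this paper an
{\it exhaustion} of $M$ is a sequence of connected open sets
$\Om_1\subset\Om_2\subset\cdots$ with union $M$, each carrying a Cheng--Yau
metric $\om_\nu$. Every Stein manifold, and in particular every open Riemann
surface, has one. Indeed a smoothly bounded strictly pseudoconvex domain
$\Om\Subset M$ in a Stein manifold has a Cheng--Yau metric, whose volume form
tends to infinity at $\partial\Om$; see \cite{CY} and \cite[\S3]{vC}. For
$n\ge2$, however, the Schwarz lemma compares only the volume forms
$\om_\nu^n$, and there is no uniformization theorem. We prove the following.

\begin{theorem}
For every exhaustion of a connected complex manifold $M$, exactly one of the
following holds.
\begin{itemize}
\item[1)] There is a closed analytic set $Z\ne M$, possibly empty, such that
$\om_\nu$ converges in $C^\infty_{\rm loc}(M\setminus Z)$ to a Cheng--Yau
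metric on $M\setminus Z$. In particular the limit is complete.
\item[2)] $\om_\nu^n\searrow0$, locally uniformly on $M$.
\end{itemize}
\label{t1.1}
\end{theorem}

\begin{theorem}
Let $M$ be a connected Stein manifold, or any complex manifold with an
exhaustion. The following are equivalent.
\begin{itemize}
\item[a)] $M$ has a Cheng--Yau metric.
\item[b)] $M$ has a Hermitian metric $h$, not necessarily complete, with
$\Ric(h)\le-h$.
\item[c)] Case 1) holds, with $Z=\emptyset$.
\end{itemize}
\label{t1.2}
\end{theorem}

For $n=1$ the set $Z$ is always empty (Remark 5.1), and these are the results
of \cite{MT} quoted above. For $n\ge2$ the closest earlier result is the
theorem of Mok and Yau \cite{MY}, that the limit is complete on bounded domains
of holomorphy and on certain Riemann domains. The recent preprint
\cite[Theorem 8.1]{P1} treats Stein Riemann domains under a hypothesis
involving the holomorphic sectional curvature of the base. Another line of work
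starts from a complete K\"ahler metric. It assumes negative Ricci curvature
together with bounded geometry \cite{CY} or bounded curvature \cite{Yi}, or
negative holomorphic sectional curvature with various side conditions
\cite{WY,HLTT,Le}, or, most recently, negatively pinched Ricci curvature
\cite{P2}. In Theorem \ref{t1.2} the only curvature hypothesis is b), which is
necessary, and Theorem \ref{t1.1} has no curvature hypothesis on a background
metric at all. To our knowledge both theorems are new for Stein manifolds of
dimension $n\ge2$.

In \S2 we collect estimates that hold for any Cheng--Yau metric. In \S3 we
construct pluricanonical forms that peak at a given point, following Donaldson
and Sun. Section 4 contains the main step: metric balls of a fixed radius for
$\om_\nu$ stay in a fixed compact subset of $M$. The reason is that they can be
covered by analytic polyhedra which are defined by finitely many pluricanonical
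forms on $M$, and so do not depend on $\nu$. The two theorems are proved in
\S5, and \S6 gives further existence criteria for Stein manifolds.

Three examples show what can happen.
\begin{itemize}
\item The ball of radius $R$ in $\CC^n$ has a Cheng--Yau metric with
$e^u=c_nR^2(R^2-|z|^2)^{-n-1}$. Letting $R\to\infty$ shows that $\CC^n$ falls
under case 2).
\item The Stein domain
\begin{equation}
M=\{(z,w)\in\CC^2:\ |z|<1,\ |zw|<1\}
\label{1.2}
\end{equation}
falls under case 1), with $Z=\{z=0\}$; see \S6. So $Z$ cannot be omitted from
Theorem \ref{t1.1}.
\item For $n\ge2$ the punctured ball satisfies b). It has no Cheng--Yau metric,
since a bounded domain with such a metric is a domain of holomorphy \cite{MY}.
So Theorem \ref{t1.2} fails for general complex manifolds.
\end{itemize}

\section{Complete K\"ahler--Einstein manifolds}

An {\it $m$-canonical form}, $m\ge1$, is a holomorphic section $s=f\,(dz)^m$ of
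the $m$th power of the canonical bundle $K$. A volume form
$\Theta=e^u\,i^{n^2}dz\wedge d\bar z$ gives the norm
$|s|_\Theta^2=|f|^2e^{-mu}$ on $K^m$, with curvature form $m\,\ddb\log\Theta$.
Two simple facts will be important:
\begin{equation}
\begin{gathered}
{}[s]:=|s|_\Theta^{2/m}\,\Theta\ \text{ does not depend on }\Theta,\\
|s|^2_\Theta\,\Theta\ \text{ does not decrease when $\Theta$ decreases.}
\end{gathered}
\label{2.1}
\end{equation}

In this section $\om$ is a Cheng--Yau metric on an $n$-dimensional manifold
$N$. Norms refer to $\om$ and $\om^n$, and $B(x,r)$ and $S(x,r)$ are open balls
and spheres. By the Bishop--Gromov inequality there are $c,C>0$, depending only
on $n$, with
\begin{equation}
\vol B(y,r)\ge c\,r^{2n}e^{-Cd(x,y)}\vol B(x,1),\qquad 0<r\le1.
\label{2.2}
\end{equation}

We begin with two standard results. The first is Yau's Schwarz lemma for volume
forms \cite{Y}, \cite[\S1]{MY}. Zeros of $\Theta$ are harmless, since the proof
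applies the maximum principle only where $\Theta>0$.

\begin{lemma}
Let $\Theta\ge0$ be a continuous volume form on $N$. Assume that on
$\{\Theta>0\}$ it is smooth, with $\ddb\log\Theta>0$ and
$(\ddb\log\Theta)^n\ge\Theta$. Then $\Theta\le\om^n$. In particular a
Cheng--Yau metric is unique.
\label{l2.1}
\end{lemma}

The second is H\"ormander's estimate, in the form given in
\cite[Ch.~VIII, Theorem 6.1]{De}. It needs only that $N$ has some complete
K\"ahler metric.

\begin{lemma}
Let $\theta$ be any K\"ahler form on $N$, and $L$ a Hermitian holomorphic line
bundle with curvature form $\ge\theta$. If $\alpha$ is a square integrable,
$\dbar$-closed, $L$-valued $(n,1)$-form, there is $v$ with $\dbar v=\alpha$ and
$\int|v|_\theta^2\,\theta^n\le\int|\alpha|_\theta^2\,\theta^n$.
\label{l2.2}
\end{lemma}

For a fixed metric on $L$, the integrand on the left is independent of
$\theta$, and the one on the right decreases when $\theta$ increases. We shall
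take $L=K^{m-1}$, so that $v$ is a section of $K^m$.

\begin{lemma}
Let $0<\gamma\le2$, and let $s$ be an $m$-canonical form on $B=B(x,m^{-1/2})$.
Then
\[
|s(x)|+m^{-1/2}|\nabla s(x)|\le C(n,\gamma)
\Bigl(\frac1{\vol B}\int_B|s|^\gamma\Bigr)^{1/\gamma}.
\]
\label{l2.3}
\end{lemma}
\pf Use the metric $m\om$. It is the curvature form of $K^m$, its Ricci
curvature is $-1/m$, and $B$ is a unit ball. The Bochner formulas give
$\Delta|s|\ge-C_n|s|$ and $\Delta|\nabla s|\ge-C_n|\nabla s|$ weakly; see
\cite[Proposition 2.1]{DS1}. Moser iteration, with the local Sobolev inequality
of \cite{SC}, bounds $|s|$ on $\frac12B$ by its $L^\gamma$ mean on $B$. It also
bounds $|\nabla s(x)|$ by the $L^2$ mean of $|\nabla s|$ on $\frac14B$.
Integration by parts against a cutoff bounds the latter by
$C\sup_{\frac12B}|s|$. \epf

\begin{lemma}
If $w\ge0$ is smooth near $\overline{B(x,r)}$ and $\Delta w\le a$ there, with
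$a\ge0$, then $\int_{B(x,r)}w\le C(n,r)\,(w(x)+a)$.
\label{l2.4}
\end{lemma}
\pf Let $\calV(t)$ be the volume of a ball of radius $t$ in the real hyperbolic
space of dimension $2n$ and Ricci curvature $-1$. Put
\[
\phi(t)=\int_t^r\frac{\calV(r)-\calV(\tau)}{\calV'(\tau)}\,d\tau
\quad (t\le r),\qquad \phi(t)=0\quad(t\ge r),
\]
and $\Phi=\phi(d(x,\cdot))$. Since $\phi'\le0$ and $\phi'(r)=0$, Laplacian
comparison gives $\Delta\Phi\ge1_{B(x,r)}-\calV(r)\delta_x$ as distributions,
relative to Riemannian measure. Pairing with $w$,
\[
\int_{B(x,r)}w-\calV(r)w(x)\le\int\Phi\,\Delta w\le a\int\Phi .
\]
The last integral is at most $C(n,r)$, by volume comparison. \epf

\section{Peak sections}

This section adapts the construction of Donaldson and Sun \cite{DS1}. Their
results, and the local versions in \cite{DS2}, are stated for compact
manifolds. We need the complete case, so we give the proof; the method is
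theirs.

We use the following facts from \cite{An,CC,CCT,CN}. Let $(N_j,\om_j,p_j)$ be
complete K\"ahler--Einstein manifolds of dimension $n$, with Einstein constants
in $[-1,0]$ and $\vol B(p_j,1)\ge\kappa>0$. A subsequence has a pointed
Gromov--Hausdorff limit $(X,p)$, with these properties.
\begin{itemize}
\item[(i)] Every tangent cone of $X$ is a metric cone over a compact space.
\item[(ii)] $X$ is the disjoint union of an open K\"ahler manifold $\calR$ and
a closed set $\calS$. There are embeddings $\phi_j$ of open sets exhausting
$\calR$ into $N_j$, compatible with the convergence, under which the metrics
and complex structures converge in $C^\infty_{\rm loc}(\calR)$.
\item[(iii)] $\calS$ has Hausdorff dimension at most $2n-4$ (it is empty if
$n=1$), and the volumes of balls converge.
\end{itemize}

\begin{proposition}
Given $n$ and $\kappa>0$, there is $\Lambda$ with the following property. If
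$\om$ is a Cheng--Yau metric on an $n$-dimensional manifold $N$ and
$\vol B(p,1)\ge\kappa$, then for some $m\le\Lambda$ there is an $m$-canonical
form $s$ on $N$ with
\begin{equation}
\int_N|s|^2\,\om^n\le\Lambda^2,\qquad |s(p)|\ge3,\qquad
|s|\le\tfrac13\ \text{ on }S(p,1).
\label{3.1}
\end{equation}
\label{p3.1}
\end{proposition}
\pf Otherwise there is a counterexample for each $\Lambda=1,2,\dots$. Pass to a
limit $(X,d,p)$, and then to a tangent cone $\calC=\lim(X,\sqrt{k_j}\,d,p)$,
with integers $k_j\to\infty$. Going far enough along the sequence for each $j$,
we obtain counterexamples $(N_j,\om_j,p_j)$ for $\Lambda=jk_j$ such that
$(N_j,k_j\om_j,p_j)\to\calC$.

By (\ref{2.2}), facts (ii) and (iii) apply to this last convergence. Write
$\calC=\calR\cup\calS$, and let $r$ be the distance to the vertex. Then
$\calR=(0,\infty)\times Y$ is the Riemannian cone over a manifold $Y$ of finite
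positive volume, and its K\"ahler form is $\om_\calC=\ddb(r^2/2)$. This is the
curvature form of the trivial bundle $L_0$ with a holomorphic frame $\sigma$ of
norm $|\sigma|=e^{-r^2/4}$.

We shall construct $s$ on $N_j$ with $m=tk_j$, where the integer $t$ is
independent of $j$ and is chosen last. In the rest of the proof, gradients and
$L^2$ norms refer to $m\om_j$ on $N_j$ and to $t\om_\calC$ on $\calR$. The
latter is the cone metric with radial variable $\varrho=\sqrt t\,r$, so norms
of functions of $(\varrho,y)$ do not depend on $t$.

Put $C_1=2\|e^{-\varrho^2/4}\|_{L^2(\calR)}+1$. By Lemma \ref{l2.3} and
(\ref{2.2}) there is $C_2\ge1$, independent of $t$ and $j$, such that every
$m$-canonical form on $N_j$ satisfies
\begin{equation}
|s(x)|+|\nabla s(x)|\le C_2\|s\|_{L^2(B_x)}
\quad\text{when } d_{\om_j}(p_j,x)\le1.
\label{3.2}
\end{equation}
Here $B_x$ is the unit ball about $x$ for $m\om_j$. Set
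$\varrho_0=1/(8C_1C_2)$, and let $\eta>0$ be small.

\smallskip
{\it Cutoffs.} There are compactly supported Lipschitz functions
$\zeta(\varrho)$ on $(0,\infty)$ and $\beta$ on $Y$, with values in $[0,1]$,
such that
\begin{equation}
\zeta=1\text{ on }[\varrho_0/2,\varrho_0],\quad
\vol\{\beta=1\}\ge\tfrac12\vol Y,\quad
\|e^{-\varrho^2/4}\nabla(\zeta\beta)\|_{L^2}\le\eta.
\label{3.3}
\end{equation}
Choose $\zeta$ first, using a logarithmic cutoff near $0$, so that
$\|e^{-\varrho^2/4}\nabla\zeta\|_{L^2}\le\eta/2$. It then suffices to make
$\int_Y|\nabla\beta|^2+\vol\{\beta\ne1\}$ arbitrarily small. For this we work
with $\om_\calC$. By (iii), the compact set $\calS\cap\{1\le r\le2\}$ is
covered by finitely many balls $B(y_i,r_i)$ with $r_i<1$ and
$\sum r_i^{2n-2}$ as small as we wish. The function
\[
\chi=\min_i\min\bigl\{1,\,(d(y_i,\cdot)/r_i-1)_+\bigr\}
\]
vanishes near that set, and
$\int|\nabla\chi|^2+\vol\{\chi\neq1\}\le C\sum r_i^{2n-2}$. By Fubini's theorem
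we can take for $\beta$ the restriction of $\chi$ to a suitable level of $r$ in
$[1,2]$.

\smallskip
{\it Comparison of the line bundles.} The bundle
$E_j=\phi_j^*K^{k_j}\otimes L_0^{-1}$ has a unitary connection whose curvature
form $\phi_j^*(k_j\om_j)-\om_\calC$ tends to zero. Here and below, convergence
on $\calR$ is uniform on compact sets. Cover the support of $\beta$ by finitely
many convex balls $O_a\Subset Y$. Take $\lambda_a\in C_0^\infty(O_a)$ with
$\lambda_a\ge0$ and $\sum\lambda_a=1$ near that support.

Parallel transport from the center of $O_a$, first along geodesics of $Y$ and
then along rays, gives unit frames $e_{a,j}$ of $E_j$ over
$(0,\infty)\times O_a$ with $\nabla e_{a,j}\to0$. Along a subsequence, the
ratios $e_{a,j}/e_{b,j}$ therefore converge on the connected overlaps to
constants $c_{ab}$ of modulus one. Given $\ep\in(0,1/20)$, the pigeonhole
principle gives $t\ge1$ with $|c_{ab}^t-1|<\ep$ for all overlaps. On the
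support of $\zeta\beta$, the section $e_j=\sum_a\lambda_ae_{a,j}^t$ of $E_j^t$
satisfies
\begin{equation}
\bigl||e_j|-1\bigr|\le\ep+o(1),\qquad
|\nabla e_j|\le\ep\sum_a|\nabla\lambda_a|+o(1)
\label{3.4}
\end{equation}
as $j\to\infty$; the second bound uses $\sum d\lambda_a=0$. We fix $\ep$, and
with it $t$, so that
$\ep\sum_a\|e^{-\varrho^2/4}\zeta\nabla\lambda_a\|_{L^2}\le\eta$.

\smallskip
{\it Correction.} Transplant $\zeta\beta\,e_j\otimes\sigma^t$ by $\phi_j$ to a
compactly supported section $\tau_j$ of $K^m$ on $N_j$. Since $\sigma$ is
holomorphic and the complex structures converge, (\ref{3.3}) and (\ref{3.4})
give $\|\tau_j\|\le C_1-1$ and $\|\dbar\tau_j\|\le3\eta$ for large $j$. Lemma
\ref{l2.2}, with $\theta=(m-1)\om_j\ge m\om_j/2$, gives $v_j$ with
$\dbar v_j=\dbar\tau_j$ and $\|v_j\|\le5\eta$. Thus $s_j=\tau_j-v_j$ is
holomorphic, and $\|s_j\|\le C_1$ if $5\eta\le1$.

On the image of $\{\varrho_0/2\le\varrho\le\varrho_0,\ \beta=1\}$ we have
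$|\tau_j|\ge7/8$ for large $j$. The volume of this set has a positive lower
bound independent of $\eta$. So if $\eta$ was chosen small enough, the set
contains a point where $|v_j|\le1/8$, and hence $|s_j|\ge3/4$. This point is
within $m\om_j$-distance $2\varrho_0$ of $p_j$. By (\ref{3.2}),
\[
|s_j(p_j)|\ge\tfrac34-2\varrho_0C_1C_2=\tfrac12 .
\]
If $d_{\om_j}(p_j,q)=1$, then $q$ is at $m\om_j$-distance $\sqrt m\to\infty$
from $p_j$, so $B_q$ misses the support of $\tau_j$ for large $j$. Hence
$|s_j(q)|\le5C_2\eta\le1/18$, again if $\eta$ was small enough. For large $j$
the form $6s_j$ thus satisfies (\ref{3.1}) with $\Lambda=jk_j\ge m$, a
contradiction. \epf

\section{General exhaustions}

Fix an exhaustion of $M$ and an auxiliary Hermitian metric $\om_0$ on $M$. Put
$V_\nu=\om_\nu^n$. A subscript $\nu$ marks norms, distances and volumes taken
with respect to $\om_\nu$. Constants are independent of $\nu$, and statements
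about a compact set apply once $\Om_\nu$ contains it.

By Lemma \ref{l2.1}, $V_{\nu+1}\le V_\nu$ on $\Om_\nu$, so $V_\nu\searrow V$.
If $V\equiv0$, we are in case 2) by Dini's theorem. {\it In this section we
assume $V\not\equiv0$.}

Write locally $V_\nu=e^{u_\nu}i^{n^2}dz\wedge d\bar z$, so that
$\om_\nu=\ddb u_\nu$. On a connected set, a decreasing limit of
plurisubharmonic functions is locally integrable or identically $-\infty$.
Since $M$ is connected, the $u_\nu$ are bounded in $L^1_{\rm loc}$ in every
chart. Integrating by parts against cutoffs shows that
\begin{equation}
T_\nu=\operatorname{tr}_{\om_0}\om_\nu\ \text{ is bounded in }L^1_{\rm loc}(M).
\label{4.1}
\end{equation}

Our first task is to find base points at which the metrics do not collapse. The
averaging argument is that of \cite{DPS}.

\begin{lemma}
There are a compact set $A\subset M$, constants $c,R_0>0$, and points
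$x_\nu\in A$, such that $V\ge c\,\om_0^n$ on $A$ and
$A_\nu=A\cap B_\nu(x_\nu,R_0)$ has $\om_0$-volume at least $c$. The functions
$\rho_\nu=d_\nu(x_\nu,\cdot)$ are bounded in $L^1_{\rm loc}(M)$.
\label{l4.1}
\end{lemma}
\pf Let $U$ be a ball, relatively compact in a chart. For $x,y\in U$,
\[
d_\nu(x,y)\le C\int_0^1T_\nu\bigl((1-t)x+ty\bigr)^{1/2}\,dt.
\]
Integrate over $U\times U$, using $(1-t)x+ty$ as a variable in place of $y$
when $t\ge1/2$ and in place of $x$ otherwise. By (\ref{4.1}),
$\iint_{U\times U}d_\nu\le C$. Since $V>0$ almost everywhere, there is a
compact $A\subset U$ of positive measure on which $V\ge c\,\om_0^n$. Choose
$x_\nu\in A$ with $\int_Ad_\nu(x_\nu,y)\,dy\le C$. For large $R_0$, the set
$A_\nu$ has at least half the measure of $A$.

We have $|\nabla\rho_\nu|^2_{\om_0}\le CT_\nu$ almost everywhere, and
$\rho_\nu\le R_0$ on $A_\nu$. The last assertion follows from (\ref{4.1}) and
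the Poincar\'e inequality on connected, smoothly bounded, relatively compact
domains containing $A$. \epf

Write $B_\nu(R)=B_\nu(x_\nu,R)$. Since $\vol_\nu A_\nu\ge c^2$, volume
comparison gives a positive lower bound for $\vol_\nu B_\nu(1)$. Hence, by
(\ref{2.2}) and Lemma \ref{l2.3}, every $m$-canonical form on $\Om_\nu$
satisfies
\begin{equation}
|s|_\nu+|\nabla s|_\nu\le Ce^{C\rho_\nu}
\Bigl(\int_{\Om_\nu}|s|_\nu^\gamma\,V_\nu\Bigr)^{1/\gamma},
\qquad C=C(m,\gamma),\quad 0<\gamma\le2.
\label{4.2}
\end{equation}

Put $\|s\|_\nu^2=\int_{\Om_\nu}|s|_\nu^2V_\nu$. By (\ref{2.1}) this is
nondecreasing in $\nu$. Let $\calH_m$ be the space of $m$-canonical forms on
$M$ with $\|s\|=\lim\|s\|_\nu<\infty$. Each $s\in\calH_m$ defines a finite
measure on $M$,
\begin{equation}
\mu_s=\lim_{\nu\to\infty}|s|_\nu^2V_\nu,\qquad\text{with }\
\mu_s\ge|s|_\nu^2V_\nu\ \text{ on }\Om_\nu.
\label{4.3}
\end{equation}
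Montel's theorem and Fatou's lemma give a {\it compactness property}. If
$s_\nu$ is an $m$-canonical form on $\Om_\nu$ with $\|s_\nu\|_\nu\le\Lambda$,
for infinitely many $\nu$, then a subsequence converges locally uniformly on
$M$ to some $s\in\calH_m$ with $\|s\|\le\Lambda$.

We do not yet know where the balls $B_\nu(R)$ lie in $M$. Even so, forms can be
approximated on them by finitely many fixed forms.

\begin{lemma}
Given $m$, $\Lambda$ and $R$, there are a finite set $\calF\subset\calH_m$ and
an index $\nu_0$ with the following property. If $\nu\ge\nu_0$ and $s$ is an
$m$-canonical form on $\Om_\nu$ with $\|s\|_\nu\le\Lambda$, then
$|s-s'|_\nu\le1/3$ on $B_\nu(R)$ for some $s'\in\calF$.
\label{l4.2}
\end{lemma}
\pf We may assume $R\ge R_0$. We first find $\delta\in(0,1)$, independent of
$\nu$, such that for $m$-canonical forms $\sigma$ on $\Om_\nu$,
\begin{equation}
\|\sigma\|_\nu\le2\Lambda,\quad |\sigma|_\nu\le\delta\text{ on }A
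\quad\Longrightarrow\quad|\sigma|_\nu\le\tfrac13\text{ on }B_\nu(R).
\label{4.4}
\end{equation}
By (\ref{4.2}), $|\sigma|_\nu^2+1\le L$ on $B_\nu(4R)$, with $L$ independent
of $\nu$ and $\sigma$. On this ball
\[
w=\log\frac{L}{|\sigma|_\nu^2+\delta^2}\ge0.
\]
If $\sigma=f(dz)^m$, then $w=\log L+mu_\nu-\log(|f|^2+\delta^2e^{mu_\nu})$, and
the last logarithm is plurisubharmonic. So $\ddb w\le m\om_\nu$, and
$\Delta_\nu w\le2mn$. For $x\in B_\nu(R)$ we have $A_\nu\subset B_\nu(x,2R)$,
and Lemma \ref{l2.4} gives
\[
\vol_\nu(A_\nu)\,\log\frac L{2\delta^2}\le C\,(w(x)+2mn).
\]
For small $\delta$ this forces $w(x)\ge\log9L$, which proves (\ref{4.4}).

On $A$ we have $|\cdot|_\nu\le C|\cdot|_{\om_0^n}$. The set
$\{s'\in\calH_m:\|s'\|\le\Lambda\}$ is precompact for uniform convergence on
$A$, so it has a finite $\delta/2C$-net $\calF$ for
$\sup_A|\cdot|_{\om_0^n}$. By the compactness property, once $\nu$ is large
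every $s$ with $\|s\|_\nu\le\Lambda$ is within $\delta/2C$ of that set. Now
apply (\ref{4.4}) to $s-s'$. \epf

\begin{proposition}
For each $R$ there are a compact set $Q\subset M$ and $c>0$ such that, for all
large $\nu$,
\[
B_\nu(R)\subset Q,\qquad V_\nu\ge c\,\om_0^n\ \text{ on }B_\nu(R).
\]
\label{p4.3}
\end{proposition}
\pf By (\ref{2.2}), unit balls centered in $B_\nu(R+1)$ have volume at least
some $\kappa>0$. Take $\Lambda$ from Proposition \ref{p3.1}. Apply Lemma
\ref{l4.2} with radius $R+2$ to each $m\le\Lambda$, and let $\calF$ be the
union of the resulting finite sets. Then for $\nu\ge\nu_0$ and each
$q\in B_\nu(R+1)$ there is $s_q\in\calF$, depending also on $\nu$, with
\begin{equation}
|s_q|_\nu(q)\ge2,\qquad |s_q|_\nu\le\tfrac23\ \text{ on }S_\nu(q,1).
\label{4.5}
\end{equation}

Given $\nu\ge\nu_0$ and $p\in B_\nu(R)$, consider the set
\[
W=\bigl\{x\in M:\ [s_p](x)>[s_q](x)\ \text{ for all }q\in S_\nu(p,1)\bigr\}.
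\]
By (\ref{2.1}), $W$ is determined by one element and one subset of $\calF$. So
$W$ is open, and only finitely many pairs $(s_p,W)$ occur as $\nu$ and $p$
vary.

At $p$ we have $|s_p|_\nu\ge2$, and $|s_q|_\nu\le2/3$ for all
$q\in S_\nu(p,1)$. By the gradient bound (\ref{4.2}) there is $r\in(0,1)$,
independent of $\nu$ and $p$, such that $|s_p|_\nu>1>|s_q|_\nu$ on
$B_\nu(p,r)$. This ball therefore lies in $W$. At a point $q\in S_\nu(p,1)$ we
have instead $|s_p|_\nu<1<|s_q|_\nu$, so $W$ misses this sphere. The closed
ball $B_\nu(p,1)\cup S_\nu(p,1)$ is compact, because $\om_\nu$ is complete, and
so it is closed in $M$. Hence the component $W_{\nu,p}$ of $W$ containing $p$
satisfies
\begin{equation}
B_\nu(p,r)\subset W_{\nu,p}\subset B_\nu(p,1)\Subset M.
\label{4.6}
\end{equation}
By (\ref{4.3}) and (\ref{2.2}),
\[
\mu_{s_p}(W_{\nu,p})\ge\int_{B_\nu(p,r)}V_\nu\ge c'>0.
\]
Distinct components of $W$ are disjoint and $\mu_{s_p}$ is finite, so only
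finitely many components of $W$ satisfy this inequality. Thus there are only
finitely many different sets $W_{\nu,p}$. The union $Q$ of their closures is
compact by (\ref{4.6}), and it contains $B_\nu(R)$ for every $\nu\ge\nu_0$.

Each point of $Q$ lies in $B_\nu(R+1)$ for some $\nu\ge\nu_0$. By (\ref{4.5}),
the forms in $\calF$ have no common zero on $Q$, so
$\sum_{s\in\calF}[s]\ge c''\om_0^n$ there. On $B_\nu(R)$ this sum is at most
$CV_\nu$, by (\ref{4.2}). \epf

\noindent{\bf Remark 4.1.} Peak sections are used to enclose a point in an
analytic polyhedron in \cite[Proposition 2.1]{DS2}. What we add is that, by
monotonicity of the volume forms and Lemma \ref{l4.2}, the polyhedra can be
taken from a finite list that serves for all $\nu$.

\section{The curvature dichotomy}

We say that $m$-canonical forms $s_0,\dots,s_n$ {\it give coordinates} at $x$
if their $1$-jets at $x$ are linearly independent. Equivalently, after
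reordering, $s_0(x)\ne0$ and the $s_i/s_0$, $i\ge1$, are local coordinates near
$x$. The points where this fails are the zeros of a holomorphic Wronskian
determinant.

Call a form $s$ on $M$ {\it admissible} if
$\sup_\nu\int_{\Om_\nu}|s|_\nu^\gamma V_\nu<\infty$ for some $\gamma\in(0,2]$.
Elements of $\calH_m$ are admissible. Define
\begin{equation}
Z=\{x\in M:\ \text{no admissible }s_0,\dots,s_n\text{ give coordinates at }x\}.
\label{5.1}
\end{equation}
As the common zero set of a family of holomorphic sections, $Z$ is a closed
analytic set. We start with a criterion for a point to lie outside $Z$.

\begin{lemma}
Let $x\in M$. Suppose that for infinitely many $\nu$ there is a smooth positive
volume form $\Theta_\nu\le V_\nu$ on $\Om_\nu$ with
$\theta_\nu=\ddb\log\Theta_\nu>0$. Suppose also that
$\theta_\nu\ge c\,\om_0$ and $\Theta_\nu\ge c\,\om_0^n$ on a fixed neighborhood
of $x$. Then, for some $m$, every $1$-jet at $x$ is attained by an element of
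$\calH_m$. In particular $x\notin Z$.
\label{l5.1}
\end{lemma}
\pf Take a coordinate ball $\{|z|<1\}$ centered at $x$ inside the given
neighborhood. Let $\chi\ge0$ be a cutoff supported in $|z|\le1/2$ and equal to
$1$ on $|z|\le1/4$. The functions
\[
\psi_\nu=(n+1)\,\chi\,\log\Bigl(|z|^2+\frac1{2\nu}\Bigr)\le0
\]
satisfy $\ddb\psi_\nu\ge-C\om_0$. So for a fixed large $m$ we have
$(m-1)\theta_\nu+\ddb\psi_\nu\ge\theta_\nu$ on $\Om_\nu$.

Let $P$ be an affine function and $\tau=\chi P(z)(dz)^m$. Apply Lemma
\ref{l2.2} on $\Om_\nu$, giving $K^{m-1}$ the metric induced by $\Theta_\nu$,
multiplied by $e^{-\psi_\nu}$. Since $\dbar\tau$ is supported in
$1/4\le|z|\le1/2$, we get $v_\nu$ with $\dbar v_\nu=\dbar\tau$ and
\[
\int_{\Om_\nu}|v_\nu|_\nu^2\,e^{-\psi_\nu}V_\nu\le
\int_{\Om_\nu}|v_\nu|_{\Theta_\nu}^2e^{-\psi_\nu}\Theta_\nu\le C.
\]
The forms $\tau-v_\nu$ are holomorphic and $\|\tau-v_\nu\|_\nu\le C$, so a
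subsequence converges to some $s\in\calH_m$. By Fatou's lemma,
$|s-\tau|^2|z|^{-2n-2}$ is integrable near $x$. Hence $s$ and $\tau$ have the
same $1$-jet at $x$. \epf

\begin{lemma}
Suppose $s_0,\dots,s_n$, defined near $x$, give coordinates at $x$. There are a
coordinate ball $U$ centered at $x$ and a constant $C$ with the following
property. For large $\nu$ and any $L\ge1$, at each point of $U$ where all
$|s_i|_\nu+|\nabla s_i|_\nu\le L$, we have
\[
C^{-1}L^{-4}\om_0\le\om_\nu\le CL^{4n}\om_0 .
\]
\label{l5.2}
\end{lemma}
\pf Say $s_0(x)\ne0$. Near $x$ we have $V_\nu\le C\om_0^n$ by monotonicity, so
$|s_0|_\nu\ge c$. Then $|d(s_i/s_0)|_\nu\le CL^2$, which is the first
inequality. The product of the eigenvalues of $\om_\nu$ relative to $\om_0$ is
bounded above, so the second follows. \epf

In the next two propositions we assume $V\not\equiv0$ and use the notation of
\S4. Together they identify $M\setminus Z$ with the set of points at bounded
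distance from $x_\nu$. The idea of estimating a distance function through the
Laplacian of the K\"ahler potential also appears in \cite{Li}.

\begin{proposition}
On $M\setminus Z$ the functions $\rho_\nu$ are locally bounded, and $\om_\nu$
converges in $C^\infty_{\rm loc}$ to a K\"ahler metric $\om$ with
$\Ric(\om)=-\om$.
\label{p5.3}
\end{proposition}
\pf Let $x\notin Z$. By (\ref{4.2}) and Lemma \ref{l5.2} there are $a>0$ and a
coordinate ball $\{|z|<1\}$ centered at $x$ on which
\begin{equation}
C^{-1}e^{-2a\rho_\nu}\om_0\le\om_\nu\le Ce^{2a\rho_\nu}\om_0.
\label{5.2}
\end{equation}
Thus $|\nabla\rho_\nu|_{\om_0}\le Ce^{a\rho_\nu}$, and the functions
$e^{-a\rho_\nu}$ are uniformly Lipschitz. Let $\bar\rho_\nu(r)$ and
$\bar u_\nu(r)$ denote means over the sphere $|z|=r$. If
$\rho_\nu(x)\to\infty$ along a subsequence, then along it
\begin{equation}
\liminf\bar\rho_\nu(r)\ge\frac1a\log\frac1{Cr}
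\qquad\text{for each }r\in(0,1/2).
\label{5.3}
\end{equation}

On a complex line $\zeta\mapsto\zeta\xi$, $|\xi|=1$, the metric $\om_\nu$
restricts to $\frac12\Delta_\zeta u_\nu\,|d\zeta|^2$. So
$|\partial_r\rho_\nu|^2\le\frac12\Delta_\zeta u_\nu$. Averaging over $\xi$
gives $2r(\bar\rho_\nu')^2\le(r\bar u_\nu')'$, and therefore
\[
\int_0^{1/2}r\,\bar\rho_\nu'(r)^2\,dr\le\tfrac14\bar u_\nu'(\tfrac12)
\le C\int_{|z|<1/2}T_\nu\le C.
\]
By Lemma \ref{l4.1}, $\bar\rho_\nu(r_\nu)\le C$ for some $r_\nu\in[1/4,1/2]$.
The Cauchy--Schwarz inequality now gives
$\bar\rho_\nu(r)\le C+C\sqrt{\log(1/r)}$, which contradicts (\ref{5.3}) for
small $r$.

So $\rho_\nu(x)$ is bounded. By the Lipschitz bound, $\rho_\nu$ is bounded on a
neighborhood of $x$. There $\om_\nu$ is uniformly equivalent to $\om_0$, by
(\ref{5.2}). Hence $u_\nu$ and $\ddb u_\nu$ are bounded, and $u_\nu$ is locally
bounded in $C^{1,\alpha}$. Equation (\ref{1.1}) reads
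$n!\det(\partial_j\partial_{\bar k}u_\nu)=e^{u_\nu}$. For solutions with
bounded complex Hessian and a positive H\"older right side, the Evans--Krylov
estimate in the form of \cite{Wa} gives interior $C^{2,\alpha}$ bounds.
Schauder estimates then bound all derivatives. Since $u_\nu$ is monotone, the
whole sequence converges smoothly near $x$. \epf

\begin{proposition}
If $\nu_j\to\infty$ and $y_j\in B_{\nu_j}(R)$, then a subsequence of $y_j$
converges to a point of $M\setminus Z$.
\label{p5.4}
\end{proposition}
\pf Take $Q$ from Proposition \ref{p4.3}, for the radius $R+2$. We may assume
$y_j\to y\in Q$. Fix $\ell$ with $Q\subset\Om_\ell$. Apply Lemma \ref{l5.1} to
the manifold $\Om_\ell$, with its constant exhaustion and the volume form
$V_\ell$. This yields forms $s_0,\dots,s_n$ on $\Om_\ell$ that give coordinates
at $y$.

By Proposition \ref{p4.3}, $|s_i|_\nu\le C$ on $B_\nu(R+2)$. By Lemma
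\ref{l2.3}, $|\nabla s_i|_\nu\le C$ on $B_\nu(R+1)$. Lemma \ref{l5.2} gives a
coordinate ball $U$ centered at $y$ with
\begin{equation}
C^{-1}\om_0\le\om_\nu\le C\om_0\quad\text{on }U\cap B_\nu(R+1).
\label{5.4}
\end{equation}
Let $U'$ be a small concentric ball, and let $j$ be large. By (\ref{5.4}), a
line segment in $U'$ starting at $y_j$ has $\om_{\nu_j}$-length less than $1$
up to its first exit from $B_{\nu_j}(R+1)$. So it never exits. Thus
$U'\subset B_{\nu_j}(R+1)$, and (\ref{5.4}) holds on all of $U'$ for
$\nu=\nu_j$. Lemma \ref{l5.1}, with $\Theta_\nu=V_\nu$, shows that $y\notin Z$.
\epf

\noindent{\bf Proof of Theorem \ref{t1.1}:} The two cases exclude each other,
and case 2) holds if $V\equiv0$. Assume $V\not\equiv0$. Proposition \ref{p5.4},
applied to the points $x_\nu$, shows that $Z\ne M$. So $M\setminus Z$ is
connected, and Proposition \ref{p5.3} provides the limit metric $\om$.

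To prove completeness, fix $o\in M\setminus Z$. Then $\rho_\nu(o)\le R_1$ for
some $R_1$. Let $y_j\in M\setminus Z$ satisfy $d_\om(o,y_j)<R$. Each $y_j$ is
joined to $o$ by a path in $M\setminus Z$ of length less than $R$, and
$\om_\nu\to\om$ uniformly on that path. So there are $\nu_j\to\infty$ with
$y_j\in B_{\nu_j}(R+R_1)$. By Proposition \ref{p5.4}, the $y_j$ have a limit
point in $M\setminus Z$. Thus bounded sets are relatively compact in
$M\setminus Z$, and $\om$ is complete. \epf

\noindent{\bf Proof of Theorem \ref{t1.2}:} Clearly c) implies a), and a)
implies b). Assume b), and put $\Theta=h^n$. Then $\ddb\log\Theta\ge h$, so
$(\ddb\log\Theta)^n\ge\Theta$. By Lemma \ref{l2.1}, $\Theta\le V_\nu$ for all
$\nu$, so case 1) holds. Lemma \ref{l5.1}, with $\Theta_\nu=\Theta$, applies at
every point. Hence $Z=\emptyset$. \epf

\noindent{\bf Remark 5.1.} If $n=1$, then $\om=V$ is locally bounded above on
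all of $M$, so it cannot be complete at a point of $Z$. Hence $Z=\emptyset$,
and we recover Proposition 7.1 and Corollary 7.3 of \cite{MT}.

\medskip
\noindent{\bf Remark 5.2.} By completeness, $M\setminus Z$ is the largest open
set on which $V$ is smooth and positive. Any two exhaustions by relatively
compact domains interlace, so by Lemma \ref{l2.1} they give the same $V$. For
such exhaustions, the case that occurs, the set $Z$ and the metric $\om$ depend
only on $M$.

\section{Stein manifolds}

In this section $M$ is a connected Stein manifold, and the $\Om_\nu\Subset M$
are smoothly bounded and strictly pseudoconvex. We give a criterion for case 1)
that involves no metric.

\begin{proposition}
Suppose that $m$-canonical forms $s_0,\dots,s_n$ on $M$, with
$\int_M[s_i]<\infty$, give coordinates at $x$. Then case 1) holds and
$x\notin Z$.
\label{p6.1}
\end{proposition}
\pf The $s_i$ are admissible, with $\gamma=2/m$, so we need only exclude case
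2). Write $s_i=f_i(dz)^m$ and
\[
\Theta=\Bigl(\sum|f_i|^2\Bigr)^{1/m}i^{n^2}dz\wedge d\bar z .
\]
Then $\int_M\Theta<\infty$. The form $\theta=\ddb\log\Theta$ is smooth and
nonnegative where $\Theta>0$, and positive on a ball $U\Subset M$ about $x$.
Since $V_\nu\to\infty$ at $\partial\Om_\nu$, the set $G=\{V_\nu<t\Theta\}$ is
relatively compact in $\Om_\nu\cap\{\Theta>0\}$. Almost every $t>0$ is a
regular value of all the functions $V_\nu/\Theta$. For such $t$, Stokes'
theorem gives the usual comparison inequality
\[
\int_G\theta^n\le\int_G\om_\nu^n\le t\int_M\Theta.
\]
In case 2) we would have $U\subset G$ for large $\nu$. Letting $t\to0$ would
give $\int_U\theta^n=0$, which is false. \epf

\begin{corollary}
A Stein manifold has a Cheng--Yau metric if it has any one of the following:
\begin{itemize}
\item[a)] a Bergman metric;
\item[b)] a bounded, smooth, strictly plurisubharmonic function;
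\item[c)] a K\"ahler metric $h$, not necessarily complete, with holomorphic
sectional curvature $\le-1$.
\end{itemize}
\label{c6.2}
\end{corollary}
\pf Condition a) says that square integrable holomorphic $n$-forms give
coordinates at every point, so Proposition \ref{p6.1} applies with $m=1$.

If $\varphi$ is as in b), repeat the proof of Lemma \ref{l5.1} with $m=1$,
using the weight $e^{-k\varphi-\psi_\nu}$ on the trivial bundle for a fixed
large $k$, and $\theta=\ddb\varphi$. Since $\varphi$ is bounded, this gives a).

In case c), Royden's Schwarz lemma \cite{Ro}, applied to the inclusion of the
complete manifold $(\Om_\nu,\om_\nu)$ in $(M,h)$, gives $\om_\nu\ge c_nh$. So
case 1) holds, and Lemma \ref{l5.1} applies at every point with
$\Theta_\nu=V_\nu$. \epf

Parts a) and b) each contain the theorem of \cite{MY} for bounded domains of
holomorphy. For c), compare \cite{Le} and \cite{P1}.

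\begin{corollary}
A smooth affine variety of log general type has a Cheng--Yau metric on the
complement of a proper analytic subset, obtained as the limit of the $\om_\nu$.
\label{c6.3}
\end{corollary}
\pf Write the variety as $X\setminus D$, with $X$ smooth and projective, $D$ a
simple normal crossing divisor, and $K_X+D$ big. For large $m$, the sections of
$mK_X+(m-1)D$ define a birational map, so they give coordinates at a general
point. Viewed as $m$-canonical forms, they have poles of order at most $m-1$
along $D$. Hence $\int[s]<\infty$, and Proposition \ref{p6.1} applies. \epf

On quasi-projective manifolds with $K_X+D$ big and nef, K\"ahler--Einstein
metrics with the weaker property of almost completeness are constructed in
\cite{TY} and \cite{DV}.

It remains to justify what was said about the domain (\ref{1.2}). The map
$(z,w)\mapsto(z,zw)$ identifies $M\setminus\{z=0\}$ with the product of a
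punctured disk and a disk. The product of their Poincar\'e metrics is a
Cheng--Yau metric. Its volume form $V'$ is a constant multiple of
\[
(\log|z|)^{-2}\,(1-|zw|^2)^{-2}
\]
times Lebesgue measure, and so extends continuously by zero to $\{z=0\}$. By
Lemma \ref{l2.1}, $V'\le V$. The same lemma bounds $V$ above by the Cheng--Yau
volume form of any relatively compact product of an annulus and a disk. These
volume forms decrease to $V'$ as the products exhaust $M\setminus\{z=0\}$.
Hence $V=V'$ off $\{z=0\}$, and Remark 5.2 gives $Z=\{z=0\}$.

\medskip
\noindent{\bf Remark 6.1.} Our argument needs an exhaustion. It does not decide
whether an arbitrary complete K\"ahler manifold with Ricci curvature $\le-1$
has a Cheng--Yau metric. Theorem \ref{t1.2} shows that this is true for Stein
manifolds.

\begin{thebibliography}{HLTT}

\bibitem[An]{An} M.~Anderson, Convergence and rigidity of manifolds under Ricci
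curvature bounds, Invent. Math. 102 (1990), 429--445.

\bibitem[CC]{CC} J.~Cheeger and T.~Colding, On the structure of spaces with
Ricci curvature bounded below I, J. Diff. Geom. 46 (1997), 406--480.

\bibitem[CCT]{CCT} J.~Cheeger, T.~Colding and G.~Tian, On the singularities of
spaces with bounded Ricci curvature, Geom. Funct. Anal. 12 (2002), 873--914.

\bibitem[CN]{CN} J.~Cheeger and A.~Naber, Regularity of Einstein manifolds and
the codimension 4 conjecture, Ann. of Math. 182 (2015), 1093--1165.

\bibitem[CY]{CY} S.-Y.~Cheng and S.-T.~Yau, On the existence of a complete
K\"ahler metric on noncompact complex manifolds and the regularity of
Fefferman's equation, Comm. Pure Appl. Math. 33 (1980), 507--544.

\bibitem[vC]{vC} C.~van Coevering, K\"ahler--Einstein metrics on strictly
pseudoconvex domains, Ann. Global Anal. Geom. 42 (2012), 287--315.

\bibitem[DV]{DV} Q.-T.~Dang and D.-V.~Vu, K\"ahler--Einstein metrics on
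quasi-projective manifolds, arXiv:2309.03858.

\bibitem[De]{De} J.-P.~Demailly, Complex Analytic and Differential Geometry,
online book, Institut Fourier, 2012.

\bibitem[DPS]{DPS} J.-P.~Demailly, T.~Peternell and M.~Schneider, K\"ahler
manifolds with numerically effective Ricci class, Compositio Math. 89 (1993),
217--240.

\bibitem[DS1]{DS1} S.~Donaldson and S.~Sun, Gromov--Hausdorff limits of
K\"ahler manifolds and algebraic geometry, Acta Math. 213 (2014), 63--106.

\bibitem[DS2]{DS2} S.~Donaldson and S.~Sun, Gromov--Hausdorff limits of
K\"ahler manifolds and algebraic geometry, II, J. Diff. Geom. 107 (2017),
327--371.

\bibitem[HLTT]{HLTT} S.~Huang, M.-C.~Lee, L.-F.~Tam and F.~Tong, Longtime
existence of K\"ahler--Ricci flow and holomorphic sectional curvature,
arXiv:1805.12328.

\bibitem[Le]{Le} M.-C.~Lee, Complete K\"ahler--Einstein metric on Stein
manifolds with negative curvature, arXiv:1910.02565.

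\bibitem[Li]{Li} Y.~Li, On collapsing Calabi--Yau fibrations, J. Diff. Geom.
117 (2021), 451--483.

\bibitem[MT]{MT} R.~Mazzeo and M.~Taylor, Curvature and uniformization, Israel
J. Math. 130 (2002), 323--346.

\bibitem[MY]{MY} N.~Mok and S.-T.~Yau, Completeness of the K\"ahler--Einstein
metric on bounded domains and the characterization of domains of holomorphy by
curvature conditions, Proc. Sympos. Pure Math. 39, Part 1 (1983), 41--59.

\bibitem[P1]{P1} K\"ahler--Ricci flow from positive closed currents on
noncompact complex manifolds, preprint, arXiv:2612.49307.

\bibitem[P2]{P2} Ricci pinching and complete K\"ahler--Einstein metrics,
preprint, arXiv:2612.48618.

\bibitem[Ro]{Ro} H.~Royden, The Ahlfors--Schwarz lemma in several complex
variables, Comment. Math. Helv. 55 (1980), 547--558.

\bibitem[SC]{SC} L.~Saloff-Coste, Uniformly elliptic operators on Riemannian
manifolds, J. Diff. Geom. 36 (1992), 417--450.

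\bibitem[TY]{TY} G.~Tian and S.-T.~Yau, Existence of K\"ahler--Einstein metrics
on complete K\"ahler manifolds and their applications to algebraic geometry, in
Mathematical Aspects of String Theory, World Scientific, 1987, 574--628.

\bibitem[Wa]{Wa} Y.~Wang, On the $C^{2,\alpha}$ regularity of the complex
Monge--Amp\`ere equations, Math. Res. Lett. 19 (2012), 939--946.

\bibitem[WY]{WY} D.~Wu and S.-T.~Yau, Invariant metrics on negatively pinched
complete K\"ahler manifolds, J. Amer. Math. Soc. 33 (2020), 103--133.

\bibitem[Y]{Y} S.-T.~Yau, A general Schwarz lemma for K\"ahler manifolds, Amer.
J. Math. 100 (1978), 197--203.

\bibitem[Yi]{Yi} H.~Yin, On Ricci forms of canonical metrics over noncompact
complex manifolds, arXiv:2604.19225.

\end{thebibliography}

\end{document}
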